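\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
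\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Total Variation Universality for Observables\\ in the Eigenbasis of Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the joint law of all matrix elements of deterministic observables between $n$ eigenvectors of an $N\times N$ Wigner matrix with smooth entry distribution. Up to an error $N^{\delta}\sqrt{n/N}$ in total variation, these $n\times n$ matrices are independent of the entire spectrum and distributed as if the eigenvectors were Haar. The range $n\leq N^{1-\eps}$ cannot be extended to $n=\eps N$. This proves, for Wigner Hamiltonians, the emergent unitary symmetry predicted in the theory of eigenstate thermalization. It also identifies the law of mesoscopic traces $\Tr f_1(W)A_1\cdots f_p(W)A_p$ without any condition on the regularity or the number of the test functions. The main tool is a structure theorem: in total variation, a smooth Wigner matrix is the sum of a matrix with only $N^\eps$ distinct eigenvalues and a small independent Gaussian matrix.
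\end{abstract}

\section{Introduction}

Voiculescu's theorem~\cite{Voiculescu} and its extensions (see~\cite{AGZ,MSBook}) state that a large Wigner matrix $W$ is asymptotically free from deterministic matrices $A_1,\dots,A_p$. In other words, the leading order of
\begin{equation}\label{eq-trace}
\Tr f_1(W)A_1\cdots f_p(W)A_p
\end{equation}
does not change if the eigenbasis of $W$ is replaced by a Haar distributed one. Cipolloni, Erd\H{o}s, and Schr\"oder~\cite{CES-therm} proved this for Sobolev test functions with an optimal error. The fluctuations of~\eqref{eq-trace} were computed by Male, Mingo, P\'ech\'e, and Speicher~\cite{MMPS} for polynomials, in~\cite{CES-CLT} for regular functions and $p=1$, and by Reker~\cite{Reker1,Reker2} for regular functions and any fixed $p$. The formulas of~\cite{Reker1}, which are our starting point, show that the annular combinatorics of second-order freeness remains valid for Sobolev functions. On the macroscopic scale, they also contain non-universal terms, for instance one involving the fourth cumulant of the entries.

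\medskip
All these results concern particular functionals of one object. If $\lambda_1\leq\dots\leq\lambda_N$ and $u_1,\dots,u_N$ denote the eigenvalues and eigenvectors of $W$, then~\eqref{eq-trace} equals
\[
\sum_{i_1,\dots,i_p}f_1(\lambda_{i_1})\cdots f_p(\lambda_{i_p})\,(u_{i_1}^*A_1u_{i_2})\cdots(u_{i_p}^*A_pu_{i_1}).
\]
The underlying question is therefore the joint law of the spectrum and the \emph{overlaps} $u_i^*Au_j$. This is also the subject of the eigenstate thermalization hypothesis~\cite{Deutsch,Srednicki}. A strong form of the hypothesis predicts that an observable truncated to a narrow energy window is a rotationally invariant random matrix. This was proposed by Foini and Kurchan~\cite{FK} and tested numerically, under the name of \emph{emergent unitary symmetry}, by Wang et al.~\cite{Wang}. In the physics literature, the truncated observable is often simply modeled by a Haar compression (see, e.g.,~\cite{BFL}).

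\medskip
For Wigner matrices, the optimal size of the overlaps was found in~\cite{CES-ETH}. Building on the eigenvector moment flow~\cite{BY}, Gaussian fluctuations were established for a single overlap in~\cite{CES-normal} and for any fixed number of overlaps by Benigni and Cipolloni~\cite{BC}. See also~\cite{BL} for recent quantitative results on eigenvector entries. A mesoscopic window, however, contains up to $N^{2-\eps}$ overlaps, and to our knowledge their joint law has not been identified before. One cannot expect independent Gaussians to describe it: even an $n\times n$ Wishart matrix with $N$ degrees of freedom is close to a Gaussian matrix in total variation only if $n\ll N^{1/3}$ (see~\cite{BDER,JL}, and~\cite{CW} for larger~$n$).

\medskip
In the present paper, we identify this law on all mesoscopic scales. Let $U_I$ be the $N\times n$ matrix formed by any $n$ eigenvectors of a Wigner matrix with smooth entry distribution, and let $V$ consist of $n$ columns of an independent Haar matrix. We show that
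\begin{equation}\label{eq-intro}
\TV\Big(\big(\lambda,(U_I^*A_jU_I)_j\big),\big(\lambda,(V^*A_jV)_j\big)\Big)\leq N^{\delta}\sqrt{n/N}
\end{equation}
for every $\delta>0$, where $\lambda=(\lambda_1,\dots,\lambda_N)$ is the full spectrum. No moments beyond the second need to match the Gaussian ones, the observables need not commute, and the indices may lie anywhere in the spectrum. Since~\eqref{eq-intro} is a total variation bound, it applies to every measurable statistic at once. For $n$ proportional to $N$, the non-universal terms mentioned above keep the left-hand side away from zero.

\medskip
The proof rests on a hidden exact symmetry. We show that $W$ is close in total variation to $H+(\text{small Gaussian matrix})$, where $H$ has only $N^\eps$ distinct eigenvalues. Given $H$, the law of this sum is invariant under rotations within each eigenspace of $H$, and these eigenspaces are much larger than $n$. The overlaps thus become functions of finitely many Gaussian quadratic forms. We then show that the eigenspaces of $H$ are almost free from the observables, and that the law of the quadratic forms is determined by a few traces. No estimate on eigenvalue gaps is needed.

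Several tools are borrowed. The reverse heat flow is from~\cite{EPRSY}. The use of rigidity to control a density relative to the Gaussian ensemble goes back to the local relaxation flow~\cite{ESY}. Hermite truncation of likelihood ratios is the basis of the low-degree method~\cite{KWB}, and it has been combined with noise to obtain total variation bounds in~\cite{HKKLMT}. Appendix~\ref{app-rigid} follows the method of characteristics of~\cite{HL}.

\medskip
The paper is organized as follows. The remainder of this section fixes the notation and collects the known results that we use. The main results are stated in Section~\ref{sect-results}. We prove the structure theorem (Theorem~\ref{thm-structure}) in Section~\ref{sect-structure} and the bound~\eqref{eq-intro} (Theorem~\ref{thm-main}) in Section~\ref{sect-main}. Three arguments of a more standard nature are given in the appendices.

\subsection{General Notation}

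We treat the real ($\beta=1$, $\F=\R$) and the complex case ($\beta=2$, $\F=\C$) together, and \emph{unitary} means orthogonal if $\beta=1$. Let $\cH$ be the space of self-adjoint $N\times N$ matrices over $\F$. A function or measure on $\cH$ is \emph{invariant} if it is invariant under unitary conjugation. An \emph{$n$-frame} is an $N\times n$ matrix over $\F$ with orthonormal columns. We write $\langle X\rangle=N^{-1}\Tr X$, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_2$ for the Euclidean (Hilbert--Schmidt) norm of a vector, matrix, or tensor. The total variation distance $\TV$ of two random variables is that of their laws. An event has \emph{very high probability} if its complement has probability $O(N^{-D})$ for every $D$, and $X\prec Y$ means that $|X|\leq N^\eps Y$ with very high probability for every $\eps>0$.

\begin{assumption}\label{as-W}
The entries $(W_{ab})_{a\leq b}$ of $W\in\cH$ are independent, with $\sqrt N W_{aa}$ distributed as $\chi_d$ and $\sqrt NW_{ab}$ distributed as $\chi_{od}$ for $a<b$.
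\begin{itemize}
\item[(i)] The variables $\chi_d,\chi_{od}$ are centered, $\E|\chi_{od}|^2=1$, and $\E\chi_{od}^2=0$ if $\beta=2$. Each of their moments is bounded uniformly in $N$.
\item[(ii)] The laws of $\chi_d$ and $\chi_{od}$ do not depend on $N$. They have densities of the form $e^{-v}$ on $\R$ and $\F$, respectively, where $v$ is smooth and each of its derivatives grows at most polynomially.
\end{itemize}
\end{assumption}

Let $\rho_{sc}(x)=\sqrt{(4-x^2)_+}/(2\pi)$ and $m(z)=\int(x-z)^{-1}\rho_{sc}(x)\dx x$. Define the quantiles $q_j\in[-2,2]$ by $\int_{-2}^{q_j}\rho_{sc}=j/N$ and set
\[
r(X):=\Big(N\sum_{j=1}^N(\lambda_j(X)-q_j)^2\Big)^{1/2},\qquad X\in\cH.
\]
By the Hoffman--Wielandt inequality, $r$ is $\sqrt N$-Lipschitz for $\|\cdot\|_2$. Moreover,
\begin{equation}\label{eq-linear}
\|X\|\leq2+\frac{r(X)}{\sqrt N},\qquad\Big|\Tr f(X)-N\int f\rho_{sc}\Big|\leq(r(X)+4)\sup|f'|,
\end{equation}
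where the supremum is over an interval containing $[-2,2]$ and the spectrum of $X$. Under Assumption~\ref{as-W}(i), eigenvalue rigidity~\cite[Thm.~7.6]{EKYY} states that $\lambda_j-q_j\prec N^{-2/3}\min(j,N+1-j)^{-1/3}$. Hence
\begin{equation}\label{eq-rigidity}
r(W)\prec1.
\end{equation}

In the proofs, we fix a small $\tau\in(0,10^{-3}]$ and use the parameters
\begin{equation}\label{eq-param}
t:=N^{-\tau},\qquad\ell:=1/t,\qquad k:=\lceil\ell^{27}\rceil,\qquad K:=k^{10}.
\end{equation}
The constants $c,C$ may change from line to line. \emph{Constants in exponents never depend on $\tau$}, and $N$ is always large enough depending on all fixed parameters, including $\tau$. We set $\cJ:=[-2-k^{-2},2+k^{-2}]$. This interval contains the spectrum of $X$ whenever $r(X)\leq\ell^2$. Finally, $h_0=1,h_1,\dots$ denote the orthonormal (Chebyshev) polynomials of $\rho_{sc}$. They satisfy
\begin{equation}\label{eq-cheb}
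|h_j(x)|\leq Ck,\qquad|h_j'(x)|\leq Ck^3\qquad\text{for }j\leq k,\ |x|\leq2+2k^{-2}.
\end{equation}

\subsection{Preliminaries Part 1: The Ornstein--Uhlenbeck Flow}

Let $\gamma$ be the GOE or GUE measure on $\cH$, with density proportional to $\exp(-\beta N\Tr X^2/4)$. The letter $G$, possibly decorated, denotes a matrix with law $\gamma$ that is independent of everything else. For $u\geq0$, let $T_u(X,\cdot)$ be the law of
\[
X_u:=e^{-u/2}X+\sqrt{1-e^{-u}}\,G.
\]
We write $T_ug$ and $\mu T_u$ for the action on functions and on measures. The semigroup $(T_u)$ is reversible for $\gamma$ and multiplies the Hermite polynomials of degree $j$ by $e^{-ju/2}$. Thus,
\begin{equation}\label{eq-hermite}
\|T_ug\|_{L^2(\gamma)}\leq e^{-ku/2}\|g\|_{L^2(\gamma)}
\end{equation}
whenever $g$ is orthogonal to all polynomials of degree at most $k$ in the matrix entries. This also holds for $g$ with values in a Hilbert space.

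Assumption~\ref{as-W}(ii) enters the proofs only through the following form of the reverse heat flow~\cite{EPRSY}. We recall its proof in Appendix~\ref{app-reverse}.

\begin{lemma}\label{lem-reverse}
Let $W$ satisfy Assumption~\ref{as-W} and let $D>0$. There is a matrix $W_0$ satisfying Assumption~\ref{as-W}(i) such that $\TV(W,e^{-5t/2}W_0+\sqrt{1-e^{-5t}}\,G)\leq N^{-D}$.
\end{lemma}

\subsection{Preliminaries Part 2: Asymptotic Freeness}

For tuples $X=(X_1,\dots,X_p)$ and $B=(B_1,\dots,B_p)$ of complex $N\times N$ matrices, we define the \emph{freeness defect}
\[
\Phi(X;B):=\Tr(X_1B_1\cdots X_pB_p)-N\varphi(X_1B_1\cdots X_pB_p).
\]
Here, $\varphi$ is the trace on the free product of two copies of $(\C^{N\times N},\langle\cdot\rangle)$, with the $X_i$ in the first copy and the $B_i$ in the second. The value of $\varphi$ is a universal polynomial in the normalized traces of the ordered subproducts of $X_1\cdots X_p$ and of $B_1\cdots B_p$ (see~\cite[Ch.~2]{MSBook}). The function $\Phi$ is linear in each of its $2p$ arguments and invariant under their simultaneous conjugation.

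We use two known estimates, both for fixed $p$ and deterministic $X_i,B_i$. If $O$ is Haar distributed on $U(N)$, $O(N)$, or $SO(N)$, then
\begin{equation}\label{eq-haar}
\E|\Phi(X;OBO^*)|^2\leq C_p\prod_i\|X_i\|^2\|B_i\|^2.
\end{equation}
Indeed, the mean is bounded by the Weingarten formula~\cite{CS} and the variance by concentration on $SU(N)$ and $SO(N)$ \cite[Sect.~4.4]{AGZ}. Note that polynomials of degree less than $N$ have the same integral over $O(N)$ and $SO(N)$. Next, if $W$ satisfies Assumption~\ref{as-W}(i), then
\begin{equation}\label{eq-CES}
\Phi\big((f_i(W))_i;B\big)\prec\prod_i\|f_i\|_{H^{p+1}(\R)}\|B_i\|.
\end{equation}
This is~\cite[Thm.~2.6]{CES-therm}. The free value is expressed there by semicircular averages, which we have replaced by empirical ones using~\eqref{eq-linear} and~\eqref{eq-rigidity}. The estimates~\eqref{eq-rigidity} and~\eqref{eq-CES} depend on the entry distribution only through the moment bounds.

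\section{Main Results}\label{sect-results}

Under Assumption~\ref{as-W}, the spectrum $\lambda=(\lambda_1,\dots,\lambda_N)$ of $W$ is almost surely simple. We multiply the normalized eigenvectors by independent uniform signs ($\beta=1$) or phases ($\beta=2$). For a set $I\subseteq\{1,\dots,N\}$ with $n$ elements, $U_I$ denotes the $n$-frame with columns $(u_i)_{i\in I}$. The set $I$ may depend measurably on $\lambda$.

\subsection{The Law of the Overlap Matrices}

\begin{theorem}[Universality of the overlap matrices]\label{thm-main}
Let $W$ satisfy Assumption~\ref{as-W}. For every $\delta>0$ there are $\tau>0$ and $N_0$ such that the following holds for all $N\geq N_0$, $1\leq n\leq N$, and $I$ as above. Let $d\leq N^\tau$ and let $A_1,\dots,A_d\in\cH$ be deterministic with
\begin{equation}\label{eq-obs}
\langle A_j\rangle=0,\qquad\langle A_iA_j\rangle=\mathbf 1_{i=j},\qquad\|A_j\|\leq N^\tau.
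\end{equation}
If $V$ is a uniformly distributed $n$-frame independent of $W$, then
\begin{equation}\label{eq-main}
\TV\Big(\big(\lambda,(U_I^*A_jU_I)_{j\leq d}\big),\big(\lambda,(V^*A_jV)_{j\leq d}\big)\Big)\leq N^\delta\sqrt{\frac nN}.
\end{equation}
\end{theorem}

By linearity, \eqref{eq-main} extends to all observables in the span of $\Id,A_1,\dots,A_d$, so the first two conditions in~\eqref{eq-obs} only amount to a choice of basis.

\begin{example}
(a) Let $\beta=2$ and $N=2^L$. Then~\eqref{eq-obs} holds for the family of all non-trivial Pauli strings acting on at most a fixed number of the $L$ qubits. The theorem thus describes all few-body observables simultaneously.

(b) Let $\Pi\in\cH$ be a projection of rank $M\in[\eps N,(1-\eps)N]$ and let $n\leq N^{1-\eps}$. Up to $o(1)$ in total variation, $U_I^*\Pi U_I$ is independent of $\lambda$ and has the Jacobi density, proportional to $\det(Y)^{\beta(M-n+1)/2-1}\det(\Id-Y)^{\beta(N-M-n+1)/2-1}$ on $\{0<Y<\Id\}$.
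\end{example}

The range of $n$ is optimal on the polynomial scale. Let $\kappa_4:=\E|\chi_{od}|^4-1-2/\beta$. The following statement is proved in Appendix~\ref{app-sharp}.

\begin{proposition}\label{prop-sharp}
Assume $\kappa_4\neq0$ and fix $\eps\in(0,1)$. Let $N$ be even, $I=\{1,\dots,\lceil\eps N\rceil\}$, $d=1$, and let $A_1$ be a traceless diagonal matrix with entries $\pm1$. Then the left-hand side of~\eqref{eq-main} stays bounded away from zero as $N\to\infty$.
\end{proposition}

\subsection{A Structure Theorem for Wigner Matrices}

The symmetry behind Theorem~\ref{thm-main} is provided by the following result, in which no observables appear.

\begin{theorem}[Few distinct eigenvalues]\label{thm-structure}
Let $W$ satisfy Assumption~\ref{as-W}. Fix $\tau\in(0,10^{-3}]$ and $D>0$, and set $t=N^{-\tau}$. For all large $N$, there is a random matrix $H\in\cH$ with at most $N^{271\tau}$ distinct eigenvalues such that
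\[
\TV\big(W,\;e^{-t}H+\sqrt{1-e^{-2t}}\,G\big)\leq N^{-D},
\]
where $G$ is a GOE or GUE matrix independent of $H$.
\end{theorem}

\subsection{Applications to Thermalization and Multi-Point Statistics}

\begin{corollary}[Emergent unitary symmetry]
In the setting of Theorem~\ref{thm-main}, let $O$ be an $n\times n$ unitary matrix, possibly depending on $\lambda$. Conjugating all matrices $U_I^*A_jU_I$ by $O$ changes their joint law with $\lambda$ by at most $2N^\delta\sqrt{n/N}$ in total variation.
\end{corollary}

\begin{proof}
Given $\lambda$, the frames $V$ and $VO$ have the same law.
\end{proof}

\begin{corollary}[Arbitrary mesoscopic test functions]\label{cor-meso}
Fix $a\in(0,1)$ and $\delta>0$, and let $W,A_1,\dots,A_d$ be as in Theorem~\ref{thm-main}. Let $\Delta\subset\R$ be an interval of length $N^{-a}$ and $\widetilde W:=OWO^*$ with an independent Haar unitary $O$. The laws of $W$ and $\widetilde W$ can be coupled such that, with probability at least $1-2N^{\delta-a/2}$, the two matrices have the same spectrum and
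\[
\Tr f_1(W)B_1\cdots f_p(W)B_p=\Tr f_1(\widetilde W)B_1\cdots f_p(\widetilde W)B_p
\]
for all $p\geq1$, all functions $f_i$ vanishing outside $\Delta$, and all $B_i\in\operatorname{span}(\Id,A_1,\dots,A_d)$.
\end{corollary}

\begin{proof}
By rigidity, $\Delta$ contains at most $n=\lfloor N^{1-a}\rfloor$ eigenvalues with very high probability. Choose $I$ to contain their indices whenever this is the case. The traces are then functions of $\lambda$ and $(U_I^*A_jU_I)_j$, and we take a maximal coupling in~\eqref{eq-main}.
\end{proof}

In particular, Corollary~\ref{cor-meso} covers the microcanonical correlation functions of the observables $e^{\ri sW}A_je^{-\ri sW}$ of all orders and at all times.

\begin{remark}
Some regularity of the entries is necessary in Theorem~\ref{thm-main}. For discrete entries, the overlaps $u_i^*Au_i$ of simple eigenvalues take only countably many values, while their Haar counterparts have a density. The proofs do apply without change to $\sqrt{1-a}\,W'+\sqrt a\,G$ for fixed $a\in(0,1)$ and any $W'$ satisfying Assumption~\ref{as-W}(i). We do not claim that the power $1/2$ in~\eqref{eq-main} or the exponent $271$ is optimal.
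\end{remark}

\section{Proof of Theorem~\ref{thm-structure} (Few Distinct Eigenvalues)}\label{sect-structure}

For $X\in\cH$, let $\omega_X$ be the law of $OXO^*$ with a Haar unitary $O$. We first show that, for the matrices of interest, $\omega_XT_t$ is almost unchanged if the eigenvalues of $X$ are merged into $K$ points with the same first $k$ moments. We then pass from these invariant measures to Wigner matrices.

\subsection{Part 1: Bounds on Densities}

\begin{lemma}\label{lem-L2}
Let $X\in\cH$, $u>0$, and $0\leq s\leq u/16$. If $\E r(X_s)\leq R$, then
\[
\Big\|\frac{\dx(\omega_XT_{s+u})}{\dx\gamma}\Big\|_{L^2(\gamma)}\leq2\exp\Big(\frac{(R+\ell)^2}{u}\Big).
\]
\end{lemma}

\begin{proof}
The functional $Q(\mu|\mu'):=\int(\dx\mu/\dx\mu')\dx\mu$ is jointly convex. For two Gaussian measures with the same covariance, a direct computation gives
\[
Q\big(T_u(Y,\cdot)|T_u(Y',\cdot)\big)=\exp\Big(\frac{\beta N\|Y-Y'\|_2^2}{2(e^u-1)}\Big)\leq\exp\big(N\|Y-Y'\|_2^2/u\big).
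\]
Let $\gamma'$ be $\gamma$ conditioned on $\{r\leq\ell\}$. By~\eqref{eq-rigidity}, $\gamma\geq\gamma'/2$ and hence $\gamma\geq\gamma'T_u/2$. Since $\omega_XT_s$ and $\gamma'$ are invariant, we can couple $Y\sim\omega_XT_s$ and $Y'\sim\gamma'$ such that they have the same ordered eigenbasis. Then $\sqrt N\|Y-Y'\|_2\leq r(Y)+\ell$, and therefore
\[
Q(\omega_XT_{s+u}|\gamma)\leq2Q(\omega_XT_sT_u|\gamma'T_u)\leq2\E\exp\big((r(X_s)+\ell)^2/u\big).
\]
Put $x=(r(X_s)-R)_+$, so that $(r(X_s)+\ell)^2\leq2(R+\ell)^2+2x^2$. Gaussian concentration gives $\P(x>y)\leq e^{-y^2/(4s)}$, with $x=0$ if $s=0$. As $u\geq16s$, it follows that $\E e^{2x^2/u}\leq2$, which proves the claim.
\end{proof}

If $g$ is an invariant function, then so is $T_ug$, and thus $T_ug(X)=\int g\,\dx(\omega_XT_u)$. The case $s=0$ of Lemma~\ref{lem-L2} therefore turns $L^2$ bounds into pointwise bounds:
\begin{equation}\label{eq-transfer}
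|T_ug(X)|\leq e^{9\ell^3}\|g\|_{L^2(\gamma)}\qquad\text{if $g$ is invariant, }r(X)\leq\ell,\text{ and }u\geq t/2.
\end{equation}

\subsection{Part 2: Merging Eigenvalues}

Fix $N_1,\dots,N_K\in\{\lfloor N/K\rfloor,\lceil N/K\rceil\}$ with sum $N$ and set $w_a:=N_a/N$. Let $E_1,\dots,E_K$ be diagonal projections of ranks $N_1,\dots,N_K$ with sum $\Id$.

\begin{lemma}\label{lem-quad}
There is a measurable map $X\mapsto x(X)\in\cJ^K$ on $\{r\leq\ell^2\}$ such that $\bar X:=\sum_ax_a(X)E_a$ satisfies $\Tr\bar X^j=\Tr X^j$ for all $j\leq k$.
\end{lemma}

\begin{proof}
Let $y_a:=q_{N_1+\dots+N_a}$, so that $|\sum_aw_af(y_a)-\int f\rho_{sc}|\leq8K^{-1}\sup_{[-2,2]}|f'|$. For $0\leq j<k$, let $\hat h_j$ be a primitive of $h_j$. On the cube $\{c\in\R^k:|c|_\infty\leq k^{-8}\}$, define
\[
x_a(c):=y_a+\sum_{i<k}c_ih_i(y_a),\qquad F_j(c):=\sum_aw_a\hat h_j(x_a(c))-\langle\hat h_j(X)\rangle.
\]
By~\eqref{eq-cheb}, $|x_a(c)-y_a|\leq Ck^{-6}$, and in particular $x_a(c)\in\cJ$. Together with~\eqref{eq-linear}, we get $|F(0)|_\infty\leq Ck/K+Ck\ell^2/N\leq Ck^{-9}$ and
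\[
\partial_iF_j(c)=\sum_aw_ah_j(x_a(c))h_i(y_a)=\mathbf 1_{i=j}+O(k^4/K+k^{-2}).
\]
Hence $c\mapsto c-F(c)$ has Lipschitz constant $O(1/k)$ for $|\cdot|_\infty$ and maps the cube into itself. Its fixed point depends continuously on $X$ and solves $F(c)=0$. This is the claim, as the $\hat h_j$ and the constants span the polynomials of degree at most $k$.
\end{proof}

The matrix $\bar X$ is far from rigid, since $r(\bar X)$ is at least of order $N/K$. However, rigidity is restored after a short time. The next lemma is proved in Appendix~\ref{app-rigid}.

\begin{lemma}\label{lem-rigid}
If $r(X)\leq\ell^2$ and $s=t/40$, then $\E r(\bar X_s)\leq\ell^{12}$.
\end{lemma}

\begin{lemma}\label{lem-merge}
If $r(X)\leq\ell^2$, then $\TV(\omega_XT_t,\omega_{\bar X}T_t)\leq\exp(-\ell^{25})$.
\end{lemma}

\begin{proof}
Let $g$ and $\bar g$ be the densities of $\omega_XT_{t/2}$ and $\omega_{\bar X}T_{t/2}$ with respect to $\gamma$. Both have $L^2(\gamma)$ norm at most $\exp(C\ell^{25})$. This follows from Lemma~\ref{lem-L2}, applied with $s=0$ for $X$, and with $s=t/40$, $u=19t/40$, and Lemma~\ref{lem-rigid} for $\bar X$.

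Let $f$ be a polynomial of degree at most $k$ on $\cH$. Then $Y\mapsto\int T_{t/2}f\,\dx\omega_Y$ is an invariant polynomial of degree at most $k$, and hence a polynomial in $\Tr Y,\dots,\Tr Y^k$. It takes the same value at $X$ and $\bar X$, which means that $g-\bar g$ is orthogonal to $f$. By~\eqref{eq-hermite},
\[
\|T_{t/2}(g-\bar g)\|_{L^2(\gamma)}\leq2\exp(C\ell^{25}-kt/4)\leq\exp(-\ell^{25}).\qedhere
\]
\end{proof}

\subsection{Part 3: Conclusion}\label{sect-construction}

\begin{proof}[Proof of Theorem~\ref{thm-structure}]
Let $X$ have the law $\gamma$ conditioned on $\{r\leq\ell^2\}$ and let $O$ be an independent Haar unitary. Denote by $\pi$ the law of the pair
\[
(x,P):=\big(x(X),(OE_aO^*)_{a\leq K}\big),\qquad\text{and set}\qquad H:=\sum_ax_aP_a.
\]
By~\eqref{eq-rigidity} and Gaussian concentration, $\gamma(r>\ell^2)\leq e^{-\ell^4/5}$. Lemma~\ref{lem-merge} thus shows that the law $\nu$ of $H$ under $\pi$ satisfies
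\begin{equation}\label{eq-nu}
\TV(\nu T_u,\gamma)\leq\eps_N:=2e^{-\ell^4/5}\qquad\text{for all }u\geq t.
\end{equation}

Given $(x,P)$, let $Y'$ and $Y''$ be independent with law $T_{2t}(H,\cdot)$. The difference $Y'-Y''$ is independent of $Y'+Y''$, and its law does not depend on $\nu$. The sum is a fixed multiple of a matrix with law $\nu T_u$, where $e^u-1=(e^{2t}-1)/2$, so that $u\geq t$. By~\eqref{eq-nu}, the law of $(Y',Y'')$ changes by at most $\eps_N$ if $\nu$ is replaced by $\gamma$. After this replacement, it equals $\gamma(\dx Y')T_{4t}(Y',\dx Y'')$ by reversibility.

Let $\cR(Y,\cdot)$ be the conditional law of $(x,P)$ given $Y'=Y$, that is,
\[
\cR(Y,\dx(x,P))\propto\exp\Big(-\frac{\beta N\|Y-e^{-t}H\|_2^2}{4(1-e^{-2t})}\Big)\pi(\dx(x,P)).
\]
This kernel is equivariant: conjugating $Y$ by a unitary conjugates $P$ by the same unitary. Consequently, the function
\[
g(Y):=\TV\Big(\int\cR(Y,\dx(x,P))\,T_{2t}(H,\cdot),\;T_{4t}(Y,\cdot)\Big)\in[0,1]
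\]
is invariant. The previous paragraph, together with~\eqref{eq-nu} for the marginal of $Y'$, gives $\int g\,\dx\gamma\leq2\eps_N$. By~\eqref{eq-transfer}, we obtain $T_tg\leq e^{9\ell^3}\sqrt{2\eps_N}\leq e^{-\ell}$ on $\{r\leq\ell\}$.

Now take $W_0$ from Lemma~\ref{lem-reverse} and consider the Markov chain
\begin{equation}\label{eq-chain}
W_0\ \xrightarrow{\ T_t\ }\ W'\ \xrightarrow{\ \cR\ }\ (x,P)\ \longrightarrow\ W'':=e^{-t}H+\sqrt{1-e^{-2t}}\,G.
\end{equation}
The distance between the law of $W''$ and that of $W_0$ evolved by $T_{5t}$ is at most
\[
\E g(W')=\E T_tg(W_0)\leq e^{-\ell}+\P(r(W_0)>\ell).
\]
The theorem follows from~\eqref{eq-rigidity} and Lemma~\ref{lem-reverse}, since $D$ is arbitrary and $K\leq N^{271\tau}$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main} (Universality of the Overlap Matrices)}\label{sect-main}

From now on, $(x,P)$ has the law defined by the chain~\eqref{eq-chain}. We connect the observables to a Haar rotated copy by a smooth path. Let $\Xi$ be the principal logarithm of a Haar distributed element of $SO(N)$ ($\beta=1$) or $U(N)$ ($\beta=2$), independent of everything else. Then $\Xi^*=-\Xi$, $\|\Xi\|\leq4$, and the law of $\Xi$ is invariant under unitary conjugation. For a matrix $B$, we write
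\[
B(s):=e^{s\Xi}Be^{-s\Xi},\qquad0\leq s\leq1.
\]

\subsection{Part 1: Freeness of the Hidden Projections}

If two families are almost free, their mixed traces are almost constant along this path.

\begin{lemma}\label{lem-path}
Let $X_1,B_1,\dots,X_p,B_p$ be deterministic matrices of norm at most one. Let $\mathfrak d$ be the sum of $|\Phi|$ over the $4^p$ pairs of tuples obtained from $(X;B)$ by replacing any subset of the entries by $\Id$. Then, for all $s$,
\[
\E\big|\partial_s\Tr\big(X_1B_1(s)\cdots X_pB_p(s)\big)\big|\leq C_p(1+\mathfrak d).
\]
\end{lemma}

\begin{proof}
The derivative is a sum of $2p$ terms $\pm\Tr(X_1F_1B_1F_2\cdots B_pF_{2p})$, where each $F_i$ is $e^{\pm s\Xi}$ or $\Xi e^{\pm s\Xi}$. Condition on the conjugacy class of $\Xi$ and apply~\eqref{eq-haar}. Up to an error $O(1)$ in $L^2$, the sum equals $N$ times its value in a model where $\Xi$ is free from $\{X_i,B_i\}_i$. This value is a polynomial with bounded coefficients in the normalized traces of the ordered subproducts of $X_1B_1\cdots X_pB_p$. Replacing each of these traces by its value under $\varphi$ causes an error $O(\mathfrak d/N)$. The result is the $s$-derivative of the trace of $X_1B_1(s)\cdots X_pB_p(s)$ in a model where $\{X_i\}_i$, $\{B_i\}_i$, and $\Xi$ are free. In that model, $\{B_i(s)\}_i$ is free from $\{X_i\}_i$ and its distribution does not depend on $s$, so the derivative vanishes.
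\end{proof}

The projections $P_a$ are defined by conditioning, and~\eqref{eq-CES} does not apply to them directly. They nevertheless inherit the freeness of $W_0$.

\begin{proposition}\label{prop-free}
For every $p$ there is $C=C(p)$ such that the following holds if $\tau$ is small enough depending on $p$. Let $Q=(P_{a_1},\dots,P_{a_p})$ with deterministic $a_i\in\{0,\dots,K\}$, where $P_0:=\Id$. Then $\E|\Phi(Q;B)|\leq\ell^C$ for all deterministic $B\in\cH^p$ with $\|B_i\|\leq1$.
\end{proposition}

\begin{proof}
Write $B_i=(B_i+G_i)-G_i$ with independent Gaussian matrices $G_i$. By multilinearity, it suffices to prove the bound for random tuples of the form $B_i=B_i^0+G_i$ with deterministic $\|B_i^0\|\leq1$. The Gaussian part will provide the non-degeneracy in Step~3. For fixed $X\in\cH$ and $B\in\cH^p$, set
\[
\Psi(X,B):=\E\big[|\Phi(Q;B)|^2\,\big|\,W_0=X\big],
\]
and consider $y(s):=(1+\Psi(W_0,B(s)))^{1/2}$. We need to show that $\E y(0)\leq\ell^C$. Since $\E y(1)\leq C$ by~\eqref{eq-haar}, it is enough to prove that $\E|y'(s)|\leq\ell^C$ for each fixed $s$. The bound $|\Phi(Q;B)|\leq C\sqrt N\|B_i\|_2\prod_{j\neq i}\|B_j\|$ and multilinearity imply
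\begin{equation}\label{eq-gradPsi}
\|\nabla_B\Psi(X,B)\|_2\leq C\sqrt{N\Psi(X,B)}\prod_i(1+\|B_i\|).
\end{equation}

\medskip\noindent
\underline{Step 1: Polynomial approximation.} Let $\psi(Y)$ be the function $B\mapsto\int|\Phi(Q;B)|^2\cR(Y,\dx(x,P))$. This is a homogeneous polynomial of degree $2p$ on $\cH^p$, which we identify with a symmetric tensor. Then $\|\psi(Y)\|_2\leq N^C$ and $\Psi(X,\cdot)=T_t\psi(X)$. Let $\psi^\flat$ be the projection of $\psi$ in $L^2(\gamma)$ onto the tensor-valued polynomials of degree at most $k$, and put $\Psi^\flat:=T_t\psi^\flat$.

The unitary group acts isometrically on tensors and $\psi$ is equivariant. Both the projection and $T_u$ preserve equivariance. Hence $g:=\|T_{t/2}(\psi-\psi^\flat)\|_2$ is an invariant function, and $\|g\|_{L^2(\gamma)}\leq N^Ce^{-kt/4}$ by~\eqref{eq-hermite}. From~\eqref{eq-transfer}, we get
\begin{equation}\label{eq-flat}
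\|\Psi(X,\cdot)-\Psi^\flat(X,\cdot)\|_2\leq T_{t/2}g(X)\leq e^{-\ell}\qquad\text{if }r(X)\leq\ell.
\end{equation}

\medskip\noindent
\underline{Step 2: Invariant theory.} The real polynomial $\Psi^\flat(X,B)$ is invariant under simultaneous conjugation and has degree at most $k$ in $X$ and $2p$ in $B$. By the first fundamental theorem for matrix invariants~\cite{Procesi}, it is a polynomial in traces of words in $X,B_1,\dots,B_p$ that obey the same degree bounds.

Fix a point $(X,B)$. By the chain rule, there is a non-commutative polynomial $\mathfrak p$ with these degree bounds such that $\Psi^\flat(X,\cdot)$ and $\Tr\mathfrak p(X,\cdot)$ have the same differential at $B$. As this differential is real, we may take $\mathfrak p=\mathfrak p^*$, with real coefficients if $\beta=1$. Let $\cD_i$ be the cyclic derivative, which maps a word to the sum of $v_2v_1$ over all its factorizations $v_1B_iv_2$. Then $\nabla_{B_i}\Psi^\flat(X,B)=(\cD_i\mathfrak p)(X,B)$. We expand $\cD_i\mathfrak p=\sum_vc_{i,v}v$ in the formal products
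\begin{equation}\label{eq-words}
v=h_{j_0}(X)B_{i_1}h_{j_1}(X)\cdots B_{i_l}h_{j_l}(X),\qquad|v|:=l<2p,\quad j_0,\dots,j_l\leq k.
\end{equation}
There are at most $k^C$ such products. By Euler's identity for homogeneous polynomials, $\Tr\mathfrak p$ differs from $\sum_{i,v}c_{i,v}\Tr(B_iv)/(|v|+1)$ by a function of $X$ alone. Applying this at the point $(X,B(s))$ gives
\begin{equation}\label{eq-euler}
|\partial_s\Psi^\flat(X,B(s))|\leq\sum_{i,v}|c_{i,v}|\,\big|\partial_s\Tr\big(B_i(s)v(X,B(s))\big)\big|.
\end{equation}

\medskip\noindent
\underline{Step 3: Non-degeneracy.} Fix $s$, $\Xi$, and $X$ with $r(X)\leq\ell$. We claim that, with very high probability in $G_1,\dots,G_p$,
\begin{equation}\label{eq-gram}
\|c\|_2\leq k^CN^{-1/2}\Big\|\sum_vc_v\,v(X,B(s))\Big\|_2\qquad\text{for all coefficient vectors }c.
\end{equation}
Indeed, $G_1(s),\dots,G_p(s)$ are again independent with law $\gamma$. By Wick's formula, Gaussian concentration, and~\eqref{eq-cheb}, each Gram entry $\langle v^*v'\rangle$ is within $k^CN^{-1/2}$ of its value in the model where the $G_i(s)$ are replaced by a semicircular system that is free from $\mathcal M:=\C^{N\times N}$. For small $\tau$, it thus suffices to bound the Gram matrix of this model from below by $k^{-C}$.

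The $L^2$ space of the model is the Fock space $\bigoplus_{l\geq0}L^2(\mathcal M)\otimes(\C^p\otimes L^2(\mathcal M))^{\otimes l}$. The element~\eqref{eq-words} has norm at most $k^C$, has no component above level $l$, and its component at level $l$ is $h_{j_0}(X)\otimes e_{i_1}\otimes\dots\otimes e_{i_l}\otimes h_{j_l}(X)$. By~\eqref{eq-linear}, $\langle h_i(X)h_j(X)\rangle=\mathbf 1_{i=j}+O(k^4\ell/N)$, so these top components have Gram matrix at least $1/4$. Let $c^{(l)}$ be the part of $c$ with $|v|=l$. If $\sum_vc_vv$ has norm one, then projecting onto level $l$ gives
\[
\|c^{(l)}\|_2\leq2+k^C\sum_{l'>l}\|c^{(l')}\|_2.
\]
Downward induction over the $2p$ levels yields $\|c\|_2\leq k^C$, which proves~\eqref{eq-gram}.

\medskip\noindent
\underline{Step 4: The bound on $y'$.} Let $\Omega$ be the event that $r(W_0)\leq\ell$ and $\max_i\|B_i\|\leq4$. It has very high probability and is independent of $\Xi$. If $\Omega$ and~\eqref{eq-gram} hold, then \eqref{eq-gradPsi} and~\eqref{eq-flat} give $|c_{i,v}|\leq k^Cy(s)$ at the point $(W_0,B(s))$. Hence, by~\eqref{eq-flat} and~\eqref{eq-euler},
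\[
|y'(s)|\leq1+k^C\sum_{i,v}\big|\partial_s\Tr\big(B_i(s)v(W_0,B(s))\big)\big|.
\]
On $\Omega$, we have $h_j(W_0)=f_j(W_0)$, where $f_j$ is $h_j$ times a smooth cutoff that equals one on $\cJ$ and vanishes for $|x|\geq2+2k^{-2}$. By~\eqref{eq-cheb} and Markov's inequality for polynomials, $\|f_j\|_{H^{2p+1}}\leq k^C$. We apply Lemma~\ref{lem-path} conditionally on $(W_0,B)$, after normalizing the matrices, and bound $\mathfrak d$ by~\eqref{eq-CES}. This shows that each term of the sum has expectation at most $k^C$ on $\Omega$. The exceptional events are negligible, since $|y'(s)|\leq CN\prod_i(1+\|B_i\|)^2$ always holds by~\eqref{eq-gradPsi}. We conclude that $\E|y'(s)|\leq\ell^C$.
\end{proof}

\subsection{Part 2: Gaussian Compressions}

We next show that the law of the compressions $Z^*C_\alpha Z$ of deterministic matrices by a thin Gaussian matrix $Z$ is controlled, in total variation, by traces of short words in the $C_\alpha$.

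Let $\cE:=\F^{N\times n}$ with the real inner product $(Z,Z')=\Re\Tr Z^*Z'$, and let $Z$ be a standard Gaussian vector of $\cE$. Let $\cA$ be a finite set with an involution $\alpha\mapsto\bar\alpha$. We consider $C^1$ paths $C_\alpha:[0,1]\to\F^{N\times N}$ with $C_{\bar\alpha}=C_\alpha^*$ and denote $s$-derivatives by a dot. Set
\[
S(s):=\big(N^{-1/2}Z^*C_\alpha(s)Z\big)_{\alpha\in\cA},\qquad\theta:=\sqrt{n/N}.
\]
Then $S(s)$ lies in $\cT:=\{\zeta\in(\F^{n\times n})^{\cA}:\zeta_{\bar\alpha}=\zeta_\alpha^*\}$, which we equip with the real inner product $(\zeta,\zeta')=\sum_\alpha\Re\Tr\zeta_\alpha^*\zeta_\alpha'$.

\begin{proposition}\label{prop-compress}
Fix $p\geq1$ and let $\log N\leq\Lambda\leq(N/n)^{1/10}$. Assume that $|\cA|$, $\|C_\alpha(s)\|$, and $\|\dot C_\alpha(s)\|$ are at most $\Lambda$, and that the Gram matrix $(\langle C_\alpha^*C_{\alpha'}\rangle)_{\alpha,\alpha'}$ is at least $1/2$ for all $s$. Then, with $C=C(p)$,
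\[
\TV(S(0),S(1))\leq\Lambda^C\big(\theta\,\cV+N\theta^{p+1}\big),\qquad\cV:=\sum_{j=1}^p\sum_{\alpha_1,\dots,\alpha_j}\int_0^1\big|\partial_s\Tr(C_{\alpha_1}\cdots C_{\alpha_j})\big|\dx s.
\]
\end{proposition}

For $\zeta\in\cT$, define a symmetric operator $L(\zeta)$ on $\cE$ by
\[
L(\zeta)Z:=N^{-1/2}\sum_\alpha C_\alpha Z\zeta_\alpha^*,\qquad\text{so that}\qquad(\zeta,S)=(Z,L(\zeta)Z).
\]
We work in the region where
\[
\mathfrak n(s,Z):=\max\Big\{\frac{\|Z\|}{4\sqrt N},\ 8\Lambda\max_{\alpha,\alpha'}\big\|N^{-1}Z^*C_\alpha^*C_{\alpha'}Z-\beta\langle C_\alpha^*C_{\alpha'}\rangle\Id\big\|\Big\}
\]
is bounded. Bernstein's inequality for Gaussian quadratic forms and a net of the unit sphere of $\F^n$ give, for each $s$,
\begin{equation}\label{eq-good}
\P(\mathfrak n\geq1)\leq C\Lambda^2\exp(Cn-cN/\Lambda^6)\leq\exp(-N^{1/3}).
\end{equation}
For a tensor-valued function $u$ on $\cE$, let $\|u\|_{j,2}^2:=\sum_{i=0}^j\E\|\nabla^iu(Z)\|_2^2$. The following is a Malliavin-type integration by parts. Its point is that the constant contains no power of $n$ or $N$.

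\begin{lemma}\label{lem-ibp}
Fix $j\geq1$ and $s$. If $u:\cE\to\cT^{\otimes j}$ is smooth and supported in $\{\mathfrak n\leq2\}$, and $F\in C_c^\infty(\cT)$ satisfies $|F|\leq1$, then
\[
\big|\E\big(u(Z),\nabla^jF(S)\big)\big|\leq\Lambda^{C(j)}\|u\|_{j,2}.
\]
\end{lemma}

\begin{proof}
Define $D:\cT\to\cE$ by $D\zeta:=2L(\zeta)Z$, and let $\Gamma:=D^*D$. The chain rule reads $\nabla(F\circ S)=D\,\nabla F(S)$. On $\{\mathfrak n\leq2\}$, the assumption on the Gram matrix gives
\[
\|D\zeta\|_2^2=\frac4N\sum_{\alpha,\alpha'}\Tr\big(\zeta_\alpha Z^*C_\alpha^*C_{\alpha'}Z\zeta_{\alpha'}^*\big)\geq2\beta\|\zeta\|_2^2-\frac1\Lambda\Big(\sum_\alpha\|\zeta_\alpha\|_2\Big)^2\geq\|\zeta\|_2^2.
\]
Thus $\Gamma\geq1$, and $R:=D\Gamma^{-1}$ satisfies $\nabla F(S)=R^*\nabla(F\circ S)$.

If $M$ is a function on $\cE$ whose values are linear maps $H_1\to H_2$ between Euclidean spaces, let $|M|_i$ be the operator norm of $\nabla^iM$ as a map $H_1\to\cE^{\otimes i}\otimes H_2$. The Leibniz rule gives $|MM'|_i\leq C_i\sum_{a\leq i}|M|_a|M'|_{i-a}$. We claim that
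\begin{equation}\label{eq-R}
|R|_i\leq\Lambda^{C(i)}\qquad\text{on }\{\mathfrak n\leq2\}.
\end{equation}
First, $|D|_0\leq\Lambda^C$ since $\|Z\|\leq8\sqrt N$. The map $Z\mapsto C_\alpha Z\zeta_\alpha^*$ has Hilbert--Schmidt norm $\sqrt\beta\|C_\alpha\|_2\|\zeta_\alpha\|_2$, which gives $|D|_1\leq\Lambda^C$. The higher derivatives of $D$ vanish. Next, $|\Gamma|_0\leq\Lambda^C$, and $\Gamma\zeta$ is the orthogonal projection onto $\cT$ of the family $(4N^{-1}\sum_{\alpha'}\zeta_{\alpha'}Z^*C_{\alpha'}^*C_\alpha Z)_\alpha$. Let $e,e'$ run over the standard orthonormal basis of $\cE$. For $Y\in\F^{n\times n}$ and $B\in\F^{N\times N}$, we compute
\begin{gather*}
\sum_e\|Ye^*BZ\|_2^2=\beta\|Y\|_2^2\|BZ\|_2^2,\qquad\sum_e\|YZ^*Be\|_2^2=\beta n\|YZ^*B\|_2^2,\\
\sum_{e,e'}\|Ye^*Be'\|_2^2=\beta^2n\|Y\|_2^2\|B\|_2^2.
\end{gather*}
Each of these is at most $CnN\|B\|^2\|Y\|_2^2$. Hence $|\Gamma|_1+|\Gamma|_2\leq\Lambda^C\theta$, and the higher derivatives of $\Gamma$ vanish. Differentiating $\Gamma\Gamma^{-1}=1$ gives $|\Gamma^{-1}|_i\leq\Lambda^{C(i)}$ by induction, and~\eqref{eq-R} follows.

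Let $\nabla^*$ be the Gaussian divergence, the adjoint of $\nabla$. It satisfies $\|\nabla^*v\|_{i-1,2}\leq C_i\|v\|_{i,2}$ for tensor-valued $v$, with a constant independent of all dimensions~\cite[Prop.~1.5.7]{Nualart}. Letting $R$ and $\nabla^*$ act on the first tensor factor, we obtain
\[
\E\big(u,\nabla^jF(S)\big)=\E\big(\nabla^*(Ru),\nabla^{j-1}F(S)\big),\qquad\|\nabla^*(Ru)\|_{j-1,2}\leq\Lambda^{C(j)}\|u\|_{j,2}.
\]
The function $\nabla^*(Ru)$ is again supported in $\{\mathfrak n\leq2\}$, so the lemma follows after $j$ steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-compress}]
Take a Lipschitz function of $\mathfrak n$ and mollify it in $Z$ on the scale $N^{-10}$. This gives a cutoff $\xi(s,Z)\in[0,1]$ that equals one for $\mathfrak n\leq1$ and zero for $\mathfrak n\geq2$. It is $N^C$-Lipschitz in $s$, and each of its $Z$-derivatives is bounded by a fixed power of $N$. By~\eqref{eq-good}, all terms below that contain $1-\xi$ or a derivative of $\xi$ are $O(\exp(-N^{1/4}))$, in expectation or in the norms $\|\cdot\|_{j,2}$. We call them negligible, as they are smaller than $N\theta^{p+1}$.

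Let $F\in C_c^\infty(\cT)$ with $|F|\leq1$. Up to negligible terms,
\begin{equation}\label{eq-interp}
\E F(S(1))-\E F(S(0))=\int_0^1\E\,\xi\,\big(\dot S,\nabla F(S)\big)\dx s.
\end{equation}
For a linear operator $M$ on $\cE$ and $\zeta\in\cT$, Gaussian integration by parts gives
\[
\E\,\xi\,(Z,MZ)e^{\ri(\zeta,S)}=\E\Big[\xi\Tr_{\cE}M+(Z,M\nabla\xi)+2\ri\,\xi\,(Z,ML(\zeta)Z)\Big]e^{\ri(\zeta,S)}.
\]
We apply this $p$ times, starting from $M=\dot L(\zeta)$, and use Fourier inversion for $F$. The result is
\begin{equation}\label{eq-expansion}
\E\,\xi\,\big(\dot S,\nabla F(S)\big)=\sum_{j=1}^p2^{j-1}\E\big(\xi a_j+b_j,\nabla^jF(S)\big)+2^p\,\E\big(\xi c,\nabla^{p+1}F(S)\big),
\end{equation}
where, with $L=L(\zeta)$, the symmetric tensors $a_j,b_j,c$ are defined by
\[
(a_j,\zeta^{\otimes j})=\tfrac1j\partial_s\Tr_{\cE}L^j,\qquad(b_j,\zeta^{\otimes j})=(Z,\dot LL^{j-1}\nabla\xi),\qquad(c,\zeta^{\otimes(p+1)})=(Z,\dot LL^pZ).
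\]

The $b_j$ are negligible. For the other terms, we use that the multilinear form $(Y_1,\dots,Y_j)\mapsto\Tr(Y_0Y_1\cdots Y_j)$ on $n\times n$ matrices has coefficient norm $n^{(j-1)/2}\|Y_0\|_2$. Passing to real coordinates changes this by at most a factor $C_j$, and neither symmetrization nor restriction to $\cT$ increases it. Since
\[
\Tr_{\cE}L^j=\beta N^{-j/2}\,\Re\sum_{\alpha_1,\dots,\alpha_j}\Tr(C_{\alpha_1}\cdots C_{\alpha_j})\Tr(\zeta_{\alpha_j}^*\cdots\zeta_{\alpha_1}^*),
\]
the choice $Y_0=\Id$ shows that the deterministic tensor $a_j$ satisfies
\[
\|a_j\|_2\leq C_j\theta^j\sum_{\alpha_1,\dots,\alpha_j}\big|\partial_s\Tr(C_{\alpha_1}\cdots C_{\alpha_j})\big|.
\]
Similarly, $c$ is $N^{-(p+1)/2}$ times a sum of at most $\Lambda^{p+1}$ such forms, with $j=p+1$ and $Y_0=Z^*\dot C_{\alpha_0}C_{\alpha_1}\cdots C_{\alpha_p}Z$. As $\|Y_0\|_{p+1,2}\leq\Lambda^CN\sqrt n$, we get $\|\xi c\|_{p+1,2}\leq\Lambda^CN\theta^{p+1}$. We now apply Lemma~\ref{lem-ibp} to each term of~\eqref{eq-expansion}, insert the result in~\eqref{eq-interp}, and take the supremum over $F$.
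\end{proof}

\subsection{Part 3: Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We may assume that $\theta=\sqrt{n/N}\leq N^{-\delta}$, since otherwise~\eqref{eq-main} is trivial. Set $p:=\lceil1/\delta\rceil+1$, so that $p\geq2$ and $N\theta^p\leq1$. All exponents $C$ below depend only on $p$, and $\tau$ is chosen small in terms of $\delta$. By the proof of Theorem~\ref{thm-structure}, we may replace $W$ by the matrix $W''$ from~\eqref{eq-chain} at a cost $O(N^{-1})$.

\medskip\noindent
\underline{Reduction to Gaussian compressions.} Condition on $(x,P)$. The law of $W''$ is invariant under conjugation by every unitary $O$ that commutes with all $P_a$. Hence $(\lambda,OU_I)$ has the same law as $(\lambda,U_I)$. For small $\tau$ we have $n\leq\min_aN_a$, so there are polar decompositions
\[
P_aU_I=V_aY_a,\qquad Y_a:=(U_I^*P_aU_I)^{1/2},
\]
with $n$-frames $V_a$ in the range of $P_a$. Averaging over $O$, we may take the $V_a$ to be uniformly distributed, independent of each other, and independent of $(\lambda,(Y_a)_a)$. We realize them as $V_a=P_aZ(Z^*P_aZ)^{-1/2}$ with an independent standard Gaussian $Z\in\cE$. For every matrix $A$, we then have
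\begin{equation}\label{eq-rep}
U_I^*AU_I=\sum_{a,b}Y_a(Z^*P_aZ)^{-1/2}\,(Z^*P_aAP_bZ)\,(Z^*P_bZ)^{-1/2}Y_b.
\end{equation}
Consider the family
\[
C_a:=\frac{P_a}{\sqrt{w_a}},\qquad C_{(a,j,b)}(s):=\frac{P_aA_j(s)P_b}{\sqrt{w_aw_b}},\qquad a,b\leq K,\ j\leq d,
\]
with the involution that fixes $a$ and maps $(a,j,b)$ to $(b,j,a)$. By~\eqref{eq-rep}, the variable
\[
\mathcal X(s):=\big(\lambda,(U_I^*A_j(s)U_I)_j\big)
\]
is a function, not depending on $s$, of $S(s)$ and $(\lambda,(Y_a)_a)$. These two arguments are independent given $(x,P,\Xi)$. Conditionally on $(x,P,\Xi)$, we therefore have $\TV(\mathcal X(0),\mathcal X(1))\leq\TV(S(0),S(1))$.

\medskip\noindent
\underline{Application of Proposition~\ref{prop-compress}.} The size conditions hold with $\Lambda:=K^3$ if $\tau$ is small. For $j\leq p$, each trace $\Tr(C_{\alpha_1}\cdots C_{\alpha_j})$ either vanishes identically or equals $\Tr(P_{a_1}B_1(s)\cdots P_{a_j}B_j(s))$ times a constant of size at most $\ell^C$, where $B_i\in\{\Id,A_1/\ell,\dots,A_d/\ell\}$. Lemma~\ref{lem-path} and Proposition~\ref{prop-free} thus give
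\[
\E\cV\leq\ell^C.
\]
By~\eqref{eq-obs}, the relevant free values are $\varphi(P_aA_j)=0$ and $\varphi(P_bA_iP_aA_j)=w_aw_b\mathbf 1_{i=j}$. Proposition~\ref{prop-free} therefore shows that the Gram matrix at $s=0$ differs from the identity by at most $\ell^C/N$ in expected norm. Along the path, it changes by at most $\cV/N$. By Markov's inequality, it is at least $1/2$ for all $s$ outside an event of probability $\ell^C/N$. Averaging Proposition~\ref{prop-compress} over $(x,P,\Xi)$, we arrive at
\[
\TV(\mathcal X(0),\mathcal X(1))\leq\frac{\ell^C}{N}+\Lambda^C\theta\,(\E\cV+1)\leq N^{C\tau}\theta.
\]

Finally, $U_I^*A_j(1)U_I=V^*A_jV$ with $V:=e^{-\Xi}U_I$. Since $e^{\Xi}$ is Haar distributed and $n<N$, the frame $V$ is uniform and independent of $\lambda$. Choosing $\tau$ with $C\tau<\delta$ completes the proof.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem-rigid} (Rigidity after Merging)}\label{app-rigid}

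Let $\operatorname{dist}(z,[-2,2])\geq t^3$. The function $x\mapsto(x-z)^{-1}$ has derivative at most $C\ell^6/(1+|z|)$ on $\cJ$. Truncating its Chebyshev series on $\cJ$ at degree $k$ causes an error of at most $C\ell^6e^{-ckt^3}/(1+|z|)$. Hence Lemma~\ref{lem-quad} and~\eqref{eq-linear} give
\begin{equation}\label{eq-initial}
\big|\langle(\bar X-z)^{-1}\rangle-m(z)\big|\leq\frac{\ell^9}{N(1+|z|)}.
\end{equation}

\medskip\noindent
\underline{Step 1: The extreme eigenvalues.} Put $a=1-e^{-s}$ and let $g\in\F^N$ have independent standard Gaussian entries with $\E|g_i|^2=1$. We compare the Gaussian processes $\sqrt a\,y^*Gy$ and $2\sqrt{a/N}\,\Re g^*y$ on the unit sphere. Their increments have variances $\frac{4a}{\beta N}(1-|y^*y'|^2)$ and $\frac{4a}{\beta N}\|y-y'\|_2^2$, and the former is the smaller one. For $z>\|\bar X\|$, the Sudakov--Fernique inequality and completing the square yield
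\[
\E\lambda_N(\bar X_s)\leq\E\max_{\|y\|_2=1}\Big(e^{-s/2}y^*\bar Xy+2\sqrt{a/N}\,\Re g^*y\Big)\leq e^{-s/2}z+ae^{s/2}\langle(z-\bar X)^{-1}\rangle.
\]
Choose $z=e^{s/2}+e^{-s/2}\geq2+t^3$, for which $m(z)=-e^{-s/2}$. By~\eqref{eq-initial}, the right-hand side is $2+O(\ell^9/N)$. The same argument applies to $-\bar X$. By Gaussian concentration, we have with very high probability
\begin{equation}\label{eq-edge}
\|\bar X_s\|\leq2+\ell/\sqrt N.
\end{equation}

\medskip\noindent
\underline{Step 2: A local law.} Realize $(\bar X_u)_{u\leq s}$ as a matrix Ornstein--Uhlenbeck process, and let $m_u(z):=\langle(\bar X_u-z)^{-1}\rangle$. We claim that, with very high probability,
\begin{equation}\label{eq-local}
|m_s(z)-m(z)|\leq\frac{2\ell^{10}}{N\eta}\quad\text{for all }z=E+\ri\eta\text{ with }|E|\leq2,\ \eta\leq N,\ N\eta\Im m(z)\geq\ell^{10}.
\end{equation}
Fix such a $z$ and let $\rho:=\Im m(z)$. Define $z_u$ by $m(z_u)=e^{(u-s)/2}m(z)$. Since $z=-m-1/m$, we have $\dot z_u=-z_u/2-m(z_u)$. Write $\eta_u=\Im z_u$ and $\rho_u=\Im m(z_u)\in[\rho/2,\rho]$, so that $-\dot\eta_u\geq\rho_u$. As $|m(z_0)|\leq e^{-s/2}$, the point $z_0$ has distance at least $cs^2\geq t^3$ from $[-2,2]$. By It\^o's formula, $\Delta_u:=m_u(z_u)-m(z_u)$ satisfies
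\[
\dx\Delta_u=\big(\tfrac12+m_u'(z_u)\big)\Delta_u\dx u+\frac{\mathbf 1_{\beta=1}}N\langle(\bar X_u-z_u)^{-3}\rangle\dx u+\dx M_u,
\]
where the martingale $M$ has quadratic variation $\dx[M]_u\leq CN^{-2}\eta_u^{-3}\Im m_u(z_u)\dx u$.

Stop the process when $|\Delta_u|$ reaches $\ell^{10}/(N\eta_u)$. Until then, $|\Delta_u|\leq\rho$ and so $\Im m_u(z_u)\leq3\rho_u$. Using $\rho_u\dx u\leq-\dx\eta_u$, we find that $[M]_u\leq C(N\eta_u)^{-2}$ and that the integral of the second drift term is $O(1/(N\eta_u))$. The exponential martingale inequality on dyadic ranges of $\eta_u$ gives $|M_u|\leq\log N/(N\eta_u)$ for all $u$, with very high probability. Together with~\eqref{eq-initial}, we obtain
\[
|\Delta_u|\leq\frac{2\ell^9}{N\eta_u}+\int_0^u\kappa_v|\Delta_v|\dx v,\qquad\kappa_v:=\frac12+\frac{\rho_v}{\eta_v}+\frac{\ell^{10}}{N\eta_v^2},
\]
where we used $|m_v'(z_v)|\leq\Im m_v(z_v)/\eta_v$. Since $N\eta\rho\geq\ell^{10}$, we have $\int_v^u\kappa\leq\log(\eta_v/\eta_u)+3$. Gronwall's inequality now yields $|\Delta_u|\leq C\ell^9\log N/(N\eta_u)$, so the process is not stopped before time $s$. A union bound over a polynomially fine net and Lipschitz continuity in $z$ prove~\eqref{eq-local}.

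\medskip\noindent
\underline{Step 3: Counting eigenvalues.} For $|E|\leq2$, the function $\eta\mapsto\eta\Im m(E+\ri\eta)$ is increasing. Choose $\eta$ with $N\eta\Im m(E+\ri\eta)=\ell^{10}$. We use Pleijel's formula in the elementary form
\[
\pi\mathbf 1_{x\leq0}=\arg(x+\ri N)-\int_\eta^N\frac{x\,\dx y}{x^2+y^2}-\frac{\eta x}{x^2+\eta^2}+O\Big(\frac{\eta^2}{x^2+\eta^2}\Big),
\]
where the first two terms add up to $\arg(x+\ri\eta)$, and $\arg(x+\ri N)=\pi/2+O(|x|/N)$. We substitute $x-E$ for $x$ and integrate against the spectral measure of $\bar X_s$ and against $\rho_{sc}$. By~\eqref{eq-edge} and~\eqref{eq-local},
\[
\Big|\#\{j:\lambda_j(\bar X_s)\leq E\}-N\int_{-2}^E\rho_{sc}\Big|\leq C\ell^{10}\log N<b:=\lceil\ell^{11}\rceil.
\]
Set $q_j=-2$ for $j\leq0$ and $q_j=2$ for $j\geq N$. With~\eqref{eq-edge}, it follows that
\[
|\lambda_j(\bar X_s)-q_j|\leq q_{j+b}-q_{j-b}+\ell N^{-1/2}\,\mathbf 1_{\min(j,N-j)\leq b}.
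\]
By the Cauchy--Schwarz inequality, $\sum_j(q_j-q_{j-1})^2\leq N^{-1}\int_{-2}^2\rho_{sc}^{-1}\leq C/N$, and hence $\sum_{j=1}^N(q_{j+b}-q_{j-b})^2\leq Cb^2/N$. We conclude that $r(\bar X_s)\leq C\ell^{11}$ with very high probability. Gaussian concentration then gives $\E r(\bar X_s)\leq\ell^{12}$.\qed

\section{Additional Proofs}

\subsection{Proof of Lemma~\ref{lem-reverse}}\label{app-reverse}

Let $f=e^{-v}$ be the density of $\chi_d$ or $\chi_{od}$. The flow acts on it through $\mathcal Lf=\frac a2\Delta f+\frac12\operatorname{div}(xf)$, with $a=2/\beta$ on the diagonal and $a=1/\beta$ off the diagonal. By Assumption~\ref{as-W}, $f$ is a Schwartz function and each $\mathcal L^jf/f$ grows at most polynomially. Fix a large integer $M$ and put $g_u:=\sum_{j<M}(-u\mathcal L)^jf/j!$. Then
\[
\partial_u\big(e^{u\mathcal L}g_u\big)=\frac{(-u)^{M-1}}{(M-1)!}e^{u\mathcal L}\mathcal L^Mf,
\]
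so that $g:=g_{5t}$ satisfies $\|e^{5t\mathcal L}g-f\|_{L^1}=O(t^M)$. The function $g$ has mass one and mean zero. In the off-diagonal case, it also has the same second moments as $f$, because these are stationary under the flow.

For a small $c=c(M)>0$, we have $|g-f|\leq f/2$ on the ball $\{|x|\leq t^{-c}\}$. The integral of $(1+|x|^2)|g|$ outside this ball is $O(t^M)$. Restrict $g$ to the ball, and restore its moments of order at most two by adding $\mathbf 1_{|x|\leq1}$ times a quadratic polynomial with coefficients $O(t^M)$. The result is a probability density that is bounded by $2f$ and lies within $O(t^M)$ of $g$ in $L^1$. The matrix $W_0$ with these entry densities satisfies Assumption~\ref{as-W}(i). Summing over the entries, the distance in the lemma is $O(N^2t^M)$, which is at most $N^{-D}$ for large $M$.\qed

\subsection{Proof of Proposition~\ref{prop-sharp}}\label{app-sharp}

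Choose $E>-2$ with $\int_{-2}^E\rho_{sc}<\eps$ and a real $f\in C_c^\infty((-2,E))$ with $\int xf\rho_{sc}=0$ and $b:=\int(x^2-1)f\rho_{sc}\neq0$. By rigidity, with very high probability,
\[
\Tr f(W)A_1=\sum_{i\in I}f(\lambda_i)(U_I^*A_1U_I)_{ii}.
\]
By~\cite[Thm.~2.4]{CES-CLT}, this converges in law to a centered Gaussian with variance $\sigma_f^2+\kappa_4b^2$, where $\sigma_f^2$ is the limiting variance for the Gaussian ensemble.

With $V$ in place of $U_I$, the same statistic equals $\Tr f(\operatorname{diag}\lambda)O^*A_1O$ with very high probability, where $O$ is a Haar unitary extending $V$. For deterministic real diagonal $Y$, we have $\E|\Tr YO^*A_1O|^2\leq C\langle Y^2\rangle$. By~\eqref{eq-rigidity}, replacing $\lambda$ by the spectrum of an independent Gaussian matrix therefore changes the statistic by $o(1)$ in probability. Its limit is thus a centered Gaussian with variance $\sigma_f^2$. The two limits differ, which proves the claim.\qed

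\end{document}
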